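\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ev}{\mathrm{ev}}
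\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}

\title{Smooth noetherian tensor triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an enhanced rigid tensor triangulated category of characteristic zero which is homologically smooth, and whose graded Hom modules are finite over a finitely generated central ring. We show that it consists of the perfect complexes on a smooth even periodic algebraic stack. This stack is the quotient by $\Gm$ of a Deligne--Mumford stack which is proper over the central ring, and its underlying space is the Balmer spectrum. We deduce the classification of thick and of localizing tensor ideals, the telescope conjecture, and an intrinsic characterization of the derived categories of smooth proper Deligne--Mumford stacks. In this setting, our theorem removes the affineness hypothesis from results of Dell'Ambrogio and Stanley.
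\end{abstract}

\maketitle

\section{Introduction and results}

Fix an algebraically closed field $k$ of characteristic zero, and let $\cK$ be a rigid tensor triangulated category over~$k$. We always assume an enhancement: $\cK$ is a small, idempotent complete, $k$-linear stable symmetric monoidal $\infty$-category in which every object is dualizable. We write $\cT$ for its Ind-completion,
\[
R:=\End^*_{\cK}(\unit)
\]
for its graded central ring, and $R^\ev$ for the even part of~$R$.

The thick tensor ideals of $\cK$ are governed by Balmer's spectrum $\Spc\cK$ \cite{Bal05}, which maps to the homogeneous spectrum of~$R$ \cite{Bal10}. Dell'Ambrogio and Stanley \cite{DS} found formal conditions for this map to be a homeomorphism: the category should be \emph{affine}, that is, generated by~$\unit$, and $R$ should be even, noetherian and regular. Under the same conditions they classified localizing subcategories. For rational ring spectra, Mathew \cite{Mat17} obtained the classification of thick subcategories with $R$ merely noetherian. Affineness is essential in both results, as the projective line shows \cite[Example~1.8]{DS}. Without it, there is not even an evident candidate for the spectrum.

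Our purpose is to construct that candidate from $\cK$ alone. It turns out to be an algebraic stack, and it determines the whole category and not just its spectrum.

The grading forces us to allow a mild twist of the structure sheaf. Let $\cY=[\cX/\Gm]$ be the quotient of a separated Deligne--Mumford stack of finite type, and let $\omega$ be its tautological line bundle. An \emph{even periodic structure} $\cO$ on $\cY$ (cf.~\cite{MM}) is given by a smooth surjection $Y_0\to\cY$ from an affine scheme, with \v Cech nerve $Y_\bullet$, and a cosimplicial commutative dg~algebra $\cO^\bullet$ whose cohomology algebra is $\bigoplus_{i\in\mathbb Z}\omega^{i}(Y_\bullet)$, with $\omega^i$ in degree~$2i$. We put $D(\cY,\cO):=\lim D(\cO^\bullet)$ and denote its dualizable objects by $\Perf(\cY,\cO)$.

\begin{thm}\label{thm:main}
Suppose that the following conditions hold:
\begin{enumerate}[\indent\rm(a)]
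\item $\cK$ is smooth over $k$, i.e., its diagonal bimodule is compact.
\item $R$ is a finitely generated $k$-algebra, and $\Hom^*_\cK(X,Y)$ is a finitely generated $R$-module for all $X,Y\in\cK$.
\end{enumerate}
Then there exist a smooth Deligne--Mumford stack $\cX$ which is proper over $\Spec R^\ev$, an action of $\Gm$ on $\cX$, an even periodic structure $\cO$ on $\cY=[\cX/\Gm]$, and symmetric monoidal equivalences
\[
\cK\simeq\Perf(\cY,\cO)\qquad\text{and}\qquad\cT\simeq D(\cY,\cO).
\]
Moreover, $\Spc\cK$ is homeomorphic to the underlying space $|\cY|$.
\end{thm}

The hypotheses are satisfied whenever $\cK$ is smooth and proper over $k$, or over $k[u^{\pm1}]$ with $|u|=2$. These are properties of the underlying dg~category, so the theorem then applies to \emph{every} rigid tensor structure on it.

Since $|\cY|$ is noetherian, \cite[Theorem~4.10]{Bal05} immediately yields:

\begin{cor}\label{cor:thick}
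Under the hypotheses of the theorem, taking supports is a bijection from the thick tensor ideals of $\cK$ to the specialization closed subsets of~$|\cY|$.
\end{cor}

The stack $\cY$ is covered by a category which is affine and weakly regular in the sense of \cite{DS}. Its residue field objects define a support $\Supp M\subseteq|\cY|$ for every $M\in\cT$, and the classification of \cite{DS} descends.

\begin{thm}\label{thm:loc}
Under the same hypotheses, $\mathcal L\mapsto\bigcup_{M\in\mathcal L}\Supp M$ is a bijection
\[
\big\{\text{localizing tensor ideals of }\cT\big\}\ \xrightarrow{\ \sim\ }\ \big\{\text{subsets of }|\cY|\big\}.
\]
\end{thm}

\begin{cor}[The telescope conjecture]\label{cor:tel}
Under the same hypotheses, every smashing tensor ideal of $\cT$ is generated by objects of~$\cK$.
\end{cor}

We can also say exactly when the twist disappears.

\begin{thm}\label{thm:classical}
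The category $\cK$ is tensor equivalent to $\Perf(\cX)$ for a smooth proper Deligne--Mumford stack $\cX$ over $k$ if and only if it is smooth and proper and each of its primes is the kernel of a $k$-linear tensor functor $\cK\to\Perf(E)$, with $E$ a field.
\end{thm}

Theorem~\ref{thm:main} is a derived counterpart of Deligne's recognition theorem for abelian tensor categories \cite{Del}, whose splitting argument we borrow. Most related results start from a given geometric object. Tannaka duality recovers a stack from its derived category \cite{BHL}; Hall \cite{Hall} and Mathew \cite{Mat15} classify thick ideals over given tame, respectively even periodic, stacks; and To\"en and Vaqui\'e \cite{TV} prove that a compact complex manifold with smooth and proper derived category is an algebraic space. Iwanari \cite{Iwa} does recognize quotient stacks abstractly, but he assumes generators with a vanishing exterior power, which play the role of vector bundles. No such objects are available to us. Field-valued points of rational tensor categories are studied in \cite{Mat17,BHR,Hys}. Proposition~\ref{prop:points} and the injectivity step of Proposition~\ref{prop:spc} belong to that circle of ideas, and we claim no novelty for them.

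The new work is to pass from points to an atlas. Smoothness makes each point a compact object, and this forces its formal neighbourhood to be regular. We algebraize that neighbourhood in the homotopy category, where only finitely many data are involved, and then recover all higher coherences from separability (Proposition~\ref{prop:chart}). Finally, a Schur functor applied to a pencil shows that finitely many of these charts detect all objects of~$\cT$ (Proposition~\ref{prop:slice}).

\begin{center} $***$ \end{center}

\begin{example}
Let $\cK$ consist of the perfect modules over a commutative dg~algebra whose cohomology $R$ is even, finitely generated and regular. Then $\cX=\Spec R$, and $|\cY|$ is the homogeneous spectrum of~$R$. This is the overlap with \cite{DS}, whose results need neither an enhancement nor a base field.
\end{example}

\begin{example}
Give $k[x,y]$ cohomological degrees $|x|=0$ and $|y|=2$, and an auxiliary grading with $x$ and $y$ of weight one. Let $\cK$ be the category of perfect weight-graded dg~modules modulo those with finite-dimensional cohomology. It is the smooth and proper category of a graded Kronecker quiver. Here $\cY=[\mathbb P^1/\Gm]$ has three points, although $R=k$. Thus the action of $\Gm$ cannot be omitted, even in the proper case.
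\end{example}

The standing assumptions on the characteristic and on duals are both needed.

\begin{example}
In characteristic $p\geq5$, the bounded derived category of the Verlinde category $\mathrm{Ver}_p$ is rigid, smooth and proper. It has no tensor functor to super vector spaces, whereas every point of an even periodic stack provides one. In any characteristic, the representations of the quiver $\bullet\to\bullet$ with the vertexwise tensor product give a smooth and proper category which is not rigid. Its spectrum is disconnected although $R=k$.
\end{example}

We do not treat singular categories. If (a) is replaced by the existence of a single generator, is $\Spc\cK$ still the space of a stack $[\cX/\Gm]$ with $\cX$ proper over $R^\ev$?

\section{Recollections}

An \emph{algebra} is a commutative algebra in the $\infty$-categorical sense, and a \emph{ring} is a commutative monoid in the homotopy category. We write $\Gamma M$ for the complex of maps $\unit\to M$ and $H^*M$ for its cohomology. An algebra $\cA$ is \emph{affine} if it generates its category of modules, which $\Gamma$ then identifies with $D(\Gamma\cA)$. Algebras over an affine algebra are affine. We write $\Loc_\otimes$ for the generated localizing tensor ideal.

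For a sequence $t=(t_1,\dots,t_n)$ we denote the Koszul object by $M/t$. Polynomial algebras are free in characteristic zero, so elements $t_i\in H^0\cA$ define a map of algebras $k[t]\to\cA$, and $\cA/t$ is again an algebra.

We assume (a) and (b) from now on, except where stated otherwise.

\subsection*{Periodic coefficients}
Let $|u|=2$. For an ordinary commutative $k$-algebra $A$, let $\cS_A$ be the category of $A[u^{\pm1}]$-modules in $\cT$, with tensor product $\otimes_A$, and put $\cS:=\cS_k$. In $\cS$ we have $H^0\unit=R^\ev$. The functor $\Gamma$ commutes with base change in $A$, and the category $\cS_A^c$ of compact objects commutes with filtered colimits in~$A$.

We call a dg~module \emph{perfect over $A$} if it is perfect over $A[u^{\pm1}]$. For $A$ regular of finite dimension, this just means that its cohomology is finitely generated. If $A$ is smooth or is a field, then a commutative dg~algebra over $k[u^{\pm1}]$ with cohomology $A[u^{\pm1}]$ is equivalent to $A[u^{\pm1}]$. Indeed, the cotangent complex of $A$ is projective, so the identity of $A$ lifts along the Postnikov tower of the connective cover.

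\begin{lemma}\label{lem:finite}
\begin{enumerate}[\rm(1)]
\item There is an object $G$ with $\cK=\Thick(G)$.
\item If $M\in\cS_A$ and $\Gamma(X\otimes M)$ is perfect over $A$ for all $X\in\cK$, then $M$ is compact.
\item Let $P$ be a ring in $\cS_A^c$ such that the image of $R^\ev$ in $H^0P$ lies in the image of~$A$. Then $\Gamma(X\otimes_AP)$ is perfect over $A$ for all $X\in\cS_A^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (a), the identity functor of $\cT$ lies in the thick subcategory generated by finitely many functors $\Gamma(X_i\otimes-)\otimes_kY_i$ with $X_i,Y_i\in\cK$. This gives (2), and also (1) with $G=\bigoplus Y_i$.

For (3), choose generators $r=(r_1,\dots,r_l)$ of $R^\ev$. By (b), the functor $\Gamma$ takes $\cS^c$ to modules which are perfect over the polynomial ring $k[r]$. Hence $N:=\Gamma(X\otimes_AP)$ is perfect over $A[r]$. There are $a_i\in A$ such that $r_i-a_i$ kills $H^*N$, and so acts nilpotently on~$N$. Thus $N$ is a retract of its Koszul object on suitable powers of the $r_i-a_i$, which is perfect over~$A$.
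\end{proof}

\begin{lemma}\label{lem:even}
Let $\Lambda$ be a noetherian local $k$-algebra, $t$ a finite sequence in its maximal ideal, and $M$ a dg $\Lambda[u^{\pm1}]$-module with finitely generated cohomology. If $H^*(M/t)$ is even, then $H^*M$ is even, $t$ is a regular sequence on $H^0M$, and $H^0(M/t)=H^0M/tH^0M$. In particular, $M/t=0$ implies $M=0$.
\end{lemma}

\begin{proof}
By induction we may assume that $t$ is a single element. Then $H^1M/tH^1M$ embeds in $H^1(M/t)=0$. Apply Nakayama's lemma and the long exact sequence.
\end{proof}

\subsection*{Schur functors}
Each partition $\nu$ of $n$ gives a summand $\mathbb S_\nu X$ of $X^{\otimes n}$, preserved by tensor functors. We use the following facts from \cite[\S1]{Del}.

The functor $\mathbb S_\nu$ kills a super vector space of dimension $(a|b)$ if and only if $\nu$ contains the rectangle with $a+1$ rows and $b+1$ columns. If $X$ has a sum of $n$ invertible objects as a direct summand, then $\mathbb S_\nu X$ has an invertible summand. If $\Sym^nX=0$ and $\Sym^n\Sigma X=0$, then $X^{\otimes n^2}=0$; for dualizable $X$ this means $X=0$.

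\subsection*{Separable rings}
A ring $\cA$ is \emph{separable} if its multiplication has a bimodule section. Ramzi \cite{Ram} proved that every separable ring underlies an essentially unique algebra, and that the homotopy category of modules over this algebra is the category of $\cA$-modules in the homotopy category. A triangle of such modules is exact if its underlying triangle is, and $N\otimes_\cA N'$ is the summand of $N\otimes N'$ cut out by the separability idempotent; see also \cite{Bal11}.

\subsection*{Formal neighbourhoods}
We need the Hodge-completed derived de Rham algebra inside an arbitrary presentable stable symmetric monoidal $k$-linear category. We recall the standard construction. Let $\mathbb L_Q$ denote the cotangent complex of $\unit\to Q$.

\begin{lemma}\label{lem:dR}
Every algebra $Q$ gives rise to an algebra $\widehat Q$ with a complete decreasing multiplicative filtration such that $\gr^*\widehat Q\simeq\Sym^*_Q(\Sigma^{-1}\mathbb L_Q)$. The construction commutes with base change along algebras whose underlying object is dualizable.
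\end{lemma}

\begin{proof}
The functor $\gr^0$ from $\mathbb N$-filtered algebras to algebras has a left adjoint $\mathrm{dR}$, and we let $\widehat Q$ be the completion of $\mathrm{dR}(Q)$. For an object $V$, let $\widetilde V$ be the filtered object with $F^1=\Sigma^{-1}V$ and $F^j=0$ for $j\neq1$. Then $\mathrm{dR}(\Sym V)=\Sym\widetilde V$.

The universal derivation is adjoint to a map $\mathrm{dR}(Q)\to Q\oplus\widetilde{\mathbb L}_Q$. We obtain natural maps
\[
Q\to\gr^0\mathrm{dR}(Q),\qquad\gr^1\mathrm{dR}(Q)\to\Sigma^{-1}\mathbb L_Q,\qquad\Sym_Q^*\gr^1\mathrm{dR}(Q)\to\gr^*\mathrm{dR}(Q).
\]
They are equivalences for free algebras, hence for all algebras by taking sifted colimits. Finally, $\mathrm{dR}$ commutes with base change because the right adjoints commute, and tensoring with a dualizable object commutes with completion.
\end{proof}

\section{Points and charts}

In this section we work in $\cS$.

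\subsection*{Points}
A \emph{point} is an affine algebra $Q$ with $H^*Q=E[u^{\pm1}]$ for a field~$E$. It defines a tensor functor $F_Q:=\Gamma(Q\otimes-)$ to $D(E[u^{\pm1}])$, whose homotopy category is that of super vector spaces over~$E$. The kernel of $F_Q$ on $\cS^c$ is a prime. We call $Q$ \emph{geometric} if $E$ is algebraically closed.

\begin{prop}\label{prop:points}
Every prime $x$ of $\cS^c$ is the kernel of a geometric point.
\end{prop}

\begin{proof}
For a dualizable object $Y$, let $D_Y:=\Sym(Y\oplus Y^\vee)[\delta^{-1}]$, where $\delta$ is the coevaluation. Over $D_Y$ the unit is a summand of~$Y$. Since $\delta^n$ is the coevaluation of $\Sym^nY$, a finite tensor product $\bigotimes D_{Y_i}$ vanishes if and only if $\bigotimes\Sym^nY_i=0$ for some~$n$.

Let $\unit_x$ be the finite localization of $\unit$ at $x$, and put
\[
D:=\unit_x\otimes\bigotimes_{X\notin x}D_{X\oplus\Sigma X}.
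\]
If $X\notin x$, then no symmetric power of $X\oplus\Sigma X$ lies in~$x$. As $x$ is prime, we get $D\neq0$. Every point under $D$ has kernel $x$, so it suffices to find one.

With $k[r]$ as in the proof of Lemma~\ref{lem:finite}, there is a residue field $\kappa$ of $k[r]$ with $D\otimes_{k[r]}\kappa\neq0$, and we replace $D$ by this algebra. Over $\unit\otimes_{k[r]}\kappa$, the Hom groups between compact objects are finite dimensional over~$\kappa$. Since $G\otimes G\in\Thick(G)$, the object $G^{\otimes n}$ is a retract of an iterated extension of at most $c^n$ shifts of $G$, for some constant~$c$. Hence $\dim_\kappa\End(G^{\otimes n})<n!$ for large $n$, and some $\mathbb S_\nu G$ vanishes. This bounds the rank of free summands of $G$ over all nonzero $D$-algebras.

Write $G\otimes D$ as the sum of a free module, on generators of either parity, and a module~$Y$. If $Y\neq0$, then $D_Y$ or $D_{\Sigma Y}$, formed over $D$, is nonzero. Passing to it increases the free rank. So after finitely many steps $G\otimes D$ is free, and $D$ is affine.

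Finally we argue as in \cite{Mat17}. If $a\in H^0D$ is not a unit, then $D/a\neq0$. If $a$ is odd, then $D\otimes_{\Sym(a)}k\neq0$, because $D$ is an extension of two shifts of it. Killing such elements transfinitely often produces a point, and we extend scalars to the algebraic closure.
\end{proof}

\subsection*{Formal charts}
Let $Q$ be a geometric point with field~$E$. It is an algebra in $\cS_E$, and it is compact there by Lemma~\ref{lem:finite}(2).

\begin{prop}\label{prop:formal}
There are variables $t=(t_1,\dots,t_n)$, an integer $m\geq1$ and a compact algebra $\widehat Q$ in $\cS_{E[[t]]}$ such that
\[
\widehat Q/t\simeq Q,\qquad H^*\widehat Q=E[[t]][u^{\pm1}],\qquad H^*(\widehat Q\otimes_EQ)\cong E^m[u^{\pm1}]
\]
as algebras, with $t$ acting as zero on the last one.
\end{prop}

\begin{proof}
We work in $\cS_E$. Since $Q$ is compact, the supercommutative Hopf algebra $H^*(Q\otimes_EQ)$ has finite rank over $E[u^{\pm1}]$. By the structure theorem in characteristic zero \cite{Kos}, it is isomorphic as an algebra to $E^m[u^{\pm1}]\otimes\Sym V$, with $V$ odd of some finite dimension~$n$. The same description then holds for the dg~algebra $\Gamma(Q\otimes_EQ)$, so its cotangent complex is free on~$V$. Base change along $Q\otimes_EQ\to Q$ gives $\mathbb L_Q\simeq Q\otimes_EV$.

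By Lemma~\ref{lem:dR} we have $\gr^*\widehat Q\simeq Q[t_1,\dots,t_n]$, with $t_i$ of degree zero and weight one. Its cohomology is even, so the $t_i$ lift to $H^0F^1\widehat Q$. The filtered Koszul object on these lifts is complete with associated graded $Q$, whence $\widehat Q/t\simeq Q$. Moreover $\widehat Q=\lim\widehat Q/F^j$ is $t$-complete, so it is an algebra over $E[[t]]$.

For $X\in\cK$, the module $\Gamma(X\otimes\widehat Q)$ is $t$-complete and has finite rank modulo~$t$. By the complete Nakayama lemma, applied one variable at a time, its cohomology is finitely generated. Hence $\widehat Q$ is compact by Lemma~\ref{lem:finite}(2). The unit $E[[t]][u^{\pm1}]\to\Gamma\widehat Q$ is an equivalence modulo $t$, hence an equivalence.

It remains to compute $\Gamma(\widehat Q\otimes_EQ)$, which is the Poincar\'e lemma. By Lemma~\ref{lem:dR} it is the completion of $E^m[u^{\pm1}]\otimes\Sym\widetilde V$. For $j>0$ the filtered complex $\Sym^j\widetilde V$ has $F^0=0$. As $V$ is odd, its associated graded lies in weights $j-n,\dots,j$. So the sum of these terms has a pro-zero tower of quotients $F^0/F^i$, and only $E^m[u^{\pm1}]$ remains. The $t_i$ act nilpotently on this finite-dimensional reduced algebra, hence as zero.
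\end{proof}

\subsection*{Algebraization}
A \emph{chart} is an affine separable algebra $\cA$ with $H^*\cA=A[u^{\pm1}]$ for a smooth $k$-algebra~$A$. Finite products of charts are charts. By Lemma~\ref{lem:finite}(2), a chart is compact in $\cS_A$, and also over any finitely generated polynomial ring surjecting onto~$A$.

If $Q$ is a geometric point, then $H^*(\cA\otimes Q)$ is a separable supercommutative algebra. It is therefore a finite product of copies of $E[u^{\pm1}]$.

\begin{prop}\label{prop:chart}
For every geometric point $Q$ there is a chart $\cA$ with $\cA\otimes Q\neq0$.
\end{prop}

\begin{proof}
\emph{Step 1: spreading out.}
There is a smooth finitely generated subalgebra $C\subseteq E$ over which $Q$ descends to a ring $Q_C\in\cS_C^c$. We can arrange that $G\otimes Q_C$ is a finite free $Q_C$-module in the homotopy category, and that $Q_C$ satisfies the hypothesis of Lemma~\ref{lem:finite}(3).

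The map $C[t]\to E[[t]]$ is regular. By Popescu's theorem \cite[Tag 07GC]{Stacks}, it is a filtered colimit of smooth $C[t]$-algebras. Over one of them, say $A'$, the algebra $\widehat Q$ descends to a ring $P'\in\cS^c_{A'}$ such that:
\begin{enumerate}[\indent(i)]
\item $P'$ satisfies the hypothesis of Lemma~\ref{lem:finite}(3);
\item the unit $A'[u^{\pm1}]\to\Gamma P'$ is an equivalence;
\item $P'/t\cong Q_C\otimes_CA'/t$ as rings in $\cS_{A'/t}$;
\item the unit of $H^0(P'\otimes_CQ_C)$ is a sum of $m$ orthogonal idempotents, and each corresponding summand of $\Gamma(P'\otimes_CQ_C)$ is equivalent to $A'[u^{\pm1}]/t$.
\end{enumerate}
Indeed, these statements hold over $E[[t]]$ by Proposition~\ref{prop:formal}. They involve only finitely many compact objects, morphisms and equations, since the modules in (ii) and (iv) are perfect by~(i).

Choose a closed point $s$ of $\Spec A'/t$, and let $c$ be its image in $\Spec C$. The fibre of $A'$ at $c$ is smooth over $k[t]$. Cutting it transversally at $s$ and localizing, we obtain an \'etale $k[t]$-algebra $A$ with $A/t=k$. Let $P\in\cS_A^c$ be the base change of $P'$. By (iii), the ring $Q_0:=P/t$ is the fibre of $Q_C$ at~$c$. We have
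\begin{equation}\label{eq:fibre}
H^*P=A[u^{\pm1}],\qquad H^*(P\otimes Q_0)\cong k^m[u^{\pm1}],
\end{equation}
with $t$ acting as zero on the second algebra. Since $G\otimes Q_0$ is free, $\Hom^*(G,N)$ is naturally a finite sum of shifts of $H^*N$ for every $Q_0$-module $N$ in the homotopy category. Thus:
\begin{equation}\label{eq:detect}
\text{a map of $Q_0$-modules is invertible if it is so on $H^*$.}
\end{equation}

Let $\cA$ be the ring in $\cS$ underlying~$P$. By \emph{shrinking} we mean inverting an element of $A$ outside the maximal ideal $\mathfrak m=(t)$. This does not affect the above.

\emph{Step 2: after shrinking, $\cA$ is separable.}
The multiplication $\mu\colon P\otimes P\to P$ is a map of compact rings in $\cS_{A\otimes A}$. Let $\Lambda$ be the local ring of $A\otimes A$ at $(\mathfrak m,\mathfrak m)$, and let $t'$ be the sequence $t$ in the second factor. By Lemma~\ref{lem:finite}(3), the algebra $B:=H^0(P\otimes P)_\Lambda$ is finite over~$\Lambda$. By \eqref{eq:fibre} and Lemma~\ref{lem:even}, we have $B/t'B=k^m$.

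Let $J$ be the kernel of the surjection $\mu\colon B\to A_{\mathfrak m}$. As $t'$ is regular on $A_{\mathfrak m}$, the quotient $J/t'J$ is the kernel of $k^m\to k$, which is an idempotent ideal. Hence $J=J^2$ by Nakayama's lemma, and $J=(1-e)B$ for an idempotent~$e$. Consider
\[
\mu\colon e(P\otimes P)_\Lambda\longrightarrow P_\Lambda.
\]
Modulo $t'$ this is the map of $Q_0$-modules $e(P\otimes Q_0)\to Q_0$, which is invertible by \eqref{eq:detect}. Applying Lemma~\ref{lem:even} to $\Gamma(G^\vee\otimes\cone\mu)$, we see that the displayed map is invertible too.

So, over $\Lambda$, multiplication by $e$ annihilates the map from the fibre of $\mu$ to $P\otimes P$. Clearing denominators, we find $e'\in H^0(P\otimes P)$ with the same property over $A\otimes A$ and with $\mu(e')\notin\mathfrak m$. After shrinking and rescaling, $\mu(e')=1$. The difference of the two inclusions $\cA\to\cA\otimes\cA$ factors through the fibre of~$\mu$, so they agree after multiplication by~$e'$. Their common value is a bimodule section of~$\mu$. By Ramzi's theorem, $\cA$ is now an algebra.

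\emph{Step 3: after shrinking, $\cA$ is affine.}
The module $\Gamma(G\otimes\cA)$ has finitely generated cohomology, so it is perfect over $\Gamma\cA$. Let $N$ be the cone of the counit
\[
\Gamma(G\otimes\cA)\otimes_{\Gamma\cA}\cA\longrightarrow G\otimes\cA.
\]
Then $H^*N=0$, and $\Hom^*(G,N)$ is finitely generated over $A[u^{\pm1}]$.

The triangles which build $Q_0=P/t$ from $P$ are triangles of $\cA$-modules in the homotopy category, hence exact triangles of $\cA$-modules. So $N\otimes_\cA Q_0$ arises from $N$ by taking successive cones of $t_1,\dots,t_n$. It is a $Q_0$-module with zero cohomology, and so it vanishes by \eqref{eq:detect}. Nakayama's lemma gives $\Hom^*(G,N)_{\mathfrak m}=0$. After shrinking we have $N=0$, so $G\otimes\cA$ lies in the thick subcategory of $\cA$-modules generated by~$\cA$. Thus $\cA$ is a chart.

\emph{Step 4: $\cA\otimes Q\neq0$.}
The module $M:=\Gamma(P\otimes Q_C)$ is perfect over $A\otimes C$, by Lemma~\ref{lem:finite}(3). Its fibre at $c$ is even and nonzero at $\mathfrak m$, by \eqref{eq:fibre}. By Lemma~\ref{lem:even}, regular parameters of $C$ at $c$ form a regular sequence on the localization of $H^0M$ at $(\mathfrak m,c)$. This localization is therefore flat over $C$, by the local criterion, and it is nonzero. Hence $\Gamma(\cA\otimes Q)=M\otimes_CE$ is nonzero.
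\end{proof}

\section{The stack}

\subsection*{A finite atlas}
So far nothing guarantees that finitely many charts suffice, nor that they detect non-compact objects. We obtain both by cutting a chart down to a locally compact object. For a quasi-compact open $U\subseteq\Spc\cS^c$, let $\cS(U)\subseteq\cS$ be the corresponding finite localization.

\begin{prop}\label{prop:slice}
Let $\cA$ be a chart, and let $Q$ be a geometric point with kernel $x$ such that $\cA\otimes Q\neq0$. Then there are a quasi-compact open $U\ni x$ and a compact object $Z$ of $\cS(U)$ with $x\in\supp Z$ and $Z\in\Loc_\otimes(\cA)$.
\end{prop}

\begin{proof}
Write $F=F_Q$ and $H^0F(\cA)=E^m$. Let $t\in A$, and let $c_1,\dots,c_d\in E$ be the distinct coordinates of its image in~$E^m$. We first construct, for some $U\ni x$, a $k[\lambda]$-module $N$ in $\cS(U)$ whose underlying object is compact and such that $F(N)$ has nonzero fibre at each $\lambda=c_i$.

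Let $V_j$ be the space of polynomials over $k$ of degree at most $j$. Evaluation at $t$ gives a map $V_d\otimes\unit\to\cA$. After applying $F$, its kernel is the line spanned by the polynomial with roots $c_1,\dots,c_d$. As $\cA$ is a filtered colimit of compact objects, this map lifts to $\phi\colon V_d\otimes\unit\to M$ with $M$ compact and $F(\phi)$ having the same kernel.

Give $\lambda$ and $\mu$ weight one. In weight-graded $k[\lambda,\mu]$-modules in $\cS$, let $W$ be the cone of the pencil
\[
V_{d-1}\otimes\unit[\lambda,\mu](-1)\longrightarrow M[\lambda,\mu],\qquad g\longmapsto\phi\big((\mu t-\lambda)g\big).
\]
Apply $F$ and specialize to a point $(\lambda:\mu)$ of $\mathbb P^1(E)$. The resulting map is injective except at the points $(c_i:1)$, where its kernel is a line. So if $W_\infty\in\cS^c$ denotes the fibre at $(1:0)$ and $F(W_\infty)$ has dimension $(a|b)$, then the fibres of $F(W)$ at the $(c_i:1)$ have dimension $(a+1|b+1)$.

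Let $\nu$ be the rectangle with $a+1$ rows and $b+1$ columns. Then $x$ lies in the complement $U$ of $\supp\mathbb S_\nu W_\infty$. Restrict to $U$, form $W':=\mathbb S_\nu W$ over $k[\lambda,\mu]$, and let $N$ be the weight zero part of $W'[\mu^{-1}]$. By the choice of $\nu$, the fibres of $F(N)$ at the $c_i$ are nonzero.

To see that $N$ is compact, note that it is the colimit of the weight pieces $W'_j$ along $\mu$, and that these pieces are compact. The graded $k[\lambda]$-module $W'/\mu$ is compact, so $\lambda$ acts invertibly on it in large weights. But $(W'/\mu)[\lambda^{-1}]=(\mathbb S_\nu W_\infty)[\lambda^{\pm1}]=0$. Hence $W'/\mu$ vanishes in large weights, and the colimit stabilizes.

Now apply this construction to generators $t_1,\dots,t_l$ of~$A$. We obtain objects $N_1,\dots,N_l$ over a common~$U$. Put
\[
Z:=\cA\otimes_{k[t_1,\dots,t_l]}(N_1\otimes\cdots\otimes N_l),
\]
where $t_i$ acts on $N_i$ through~$\lambda$. This object lies in $\Loc_\otimes(\cA)$. It is compact in $\cS(U)$, because $\cA$ is compact over the polynomial ring and each $N_i$ is compact. Finally $F(Z)\neq0$, since both factors have nonzero fibre at the point of $E^l$ given by any projection $A\to E^m\to E$.
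\end{proof}

\begin{cor}\label{cor:atlas}
There is a chart $\cA$ with $\unit\in\Loc_\otimes(\cA)$, both in $\cS$ and in $\cT$.
\end{cor}

\begin{proof}
By Propositions \ref{prop:points}, \ref{prop:chart} and~\ref{prop:slice}, the space $\Spc\cS^c$ is covered by the supports of objects $Z$ as above. These supports are constructible, so finitely many of them suffice, say those of $Z_i\in\cS(U_i)$. Let $\cA$ be the product of the corresponding charts.

Write $\supp Z_i=U_i\smallsetminus U_i'$ with $U_i'$ quasi-compact open. Tensor together the idempotent triangles \cite{BF} of all the $U_i$ and~$U_i'$. This exhibits $\unit$ as a finite iterated extension of the idempotents of the atoms in the Boolean algebra generated by these sets. Each atom lies in some $\supp Z_i$, so its idempotent lies in $\Loc_\otimes(Z_i)\subseteq\Loc_\otimes(\cA)$. This proves the claim in~$\cS$. The claim in $\cT$ follows because $\unit$ is a summand of $\unit[u^{\pm1}]$.
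\end{proof}

\subsection*{The groupoid}
Fix $\cA$ as in Corollary~\ref{cor:atlas}.

\begin{lemma}\label{lem:etale}
Let $\cA'$ be an affine algebra in $\cS$ with $H^*\cA'=A'[u^{\pm1}]$ and $A'$ smooth. Then $H^*(\cA\otimes_\cS\cA')$ is even. Its degree zero part is finite over $A\otimes A'$, and is \'etale and faithfully flat over~$A'$.
\end{lemma}

\begin{proof}
The cohomology is finitely generated by Lemma~\ref{lem:finite}(3). Each maximal ideal of $A'$ defines a geometric point $Q$ under $\cA'$, and $H^*(\cA\otimes_\cS Q)$ is a nonempty finite product of copies of $k[u^{\pm1}]$. Apply Lemma~\ref{lem:even} at each maximal ideal of $A\otimes A'$, using regular parameters of~$A'$. It shows that the cohomology is even and flat over $A'$, with nonempty \'etale closed fibres.
\end{proof}

Take $\cA'=\cA$. Then $B:=H^0(\cA\otimes_\cS\cA)$ is flat over $A$. As $\cA$ is affine, the K\"unneth formula makes $\Spec B\rightrightarrows\Spec A$ a groupoid, with nerve $\Spec H^0(\cA^{\otimes\bullet+1})$. It is \'etale and has finite diagonal. Its quotient $\cX$ is therefore a smooth separated Deligne--Mumford stack of finite type, with a map to $\Spec R^\ev$. It does not depend on $\cA$, since any two choices can be compared with their product.

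Next take $\cA'=k[u^{\pm1}]\otimes_k\cA$, so that $\cA\otimes_\cS\cA'=\cA\otimes_\cT\cA$. Here $A'=A[w^{\pm1}]$, where $w$ is the ratio of the two copies of~$u$. Thus $B':=H^0(\cA\otimes_\cT\cA)$ is smooth over $A$, and $\Spec B'\rightrightarrows\Spec A$ presents a smooth algebraic stack~$\cY$. The cocycle $w$ defines a line bundle $\omega$ on it, which is trivialized by $u$ over $\Spec A$.

This trivialization maps $\Spec A$ to the frame bundle of~$\omega$. The map is \'etale and surjective, because its base change to the cover $\Spec A[w^{\pm1}]$ is $\Spec B'\to\Spec A[w^{\pm1}]$. The induced groupoid has coordinate ring $B'/(w-1)=B$. Hence the frame bundle is $\cX$, that is,
\[
\cY=[\cX/\Gm],
\]
and $\cO^\bullet:=\Gamma(\cA^{\otimes_\cT\bullet+1})$ is an even periodic structure on~$\cY$.

Quasi-coherent sheaves on $\cX$ have bounded cohomological dimension, since pushforward to the coarse space is exact in characteristic zero. The same holds on $\cY$, where cohomology is a direct summand of cohomology on~$\cX$.

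\subsection*{Descent}
The next argument follows \cite{MM}. It applies to any rigidly-compactly generated $\cT$.

\begin{lemma}\label{lem:descent}
Let $\cA$ be an affine algebra such that $\cA\otimes-$ is conservative and $H^*(\cA\otimes\cA)$ is flat over $H^*\cA$. Assume that comodules over this Hopf algebroid have bounded cohomological dimension. Then $\cT\simeq\lim D(\Gamma\cA^{\otimes\bullet+1})$.
\end{lemma}

\begin{proof}
The limit is the category of cartesian cosimplicial $\cA^{\otimes\bullet+1}$-modules $N^\bullet$, and the canonical functor from $\cT$ has right adjoint $\Tot$. For $M\in\cT$, the spectral sequence computing $H^*\Tot(M\otimes N^\bullet)$ starts from the cohomology of the comodule $H^*(M\otimes N^0)$. So it has a horizontal vanishing line independent of~$M$. Replacing $M$ by $X\otimes M$ for compact $X$, we see that $M\mapsto\Tot(M\otimes N^\bullet)$ preserves coproducts.

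It follows that $M\otimes\Tot N^\bullet\simeq\Tot(M\otimes N^\bullet)$ for all $M$, since this is true for dualizable~$M$. For $M=\cA$ the right side is~$N^0$. Thus the counit is invertible. The left adjoint is conservative, so it is an equivalence.
\end{proof}

\section{Thick and localizing ideals}

\subsection*{Residue field objects}
The category of $\cA$-modules is affine and weakly regular. For $\mathfrak p\in\Spec A$ let $K(\mathfrak p)$ be its residue field object, the Koszul algebra of $\cA_{\mathfrak p}$ on regular parameters. It is a point, so $M\otimes K(\mathfrak p)$ is a coproduct of shifts of $K(\mathfrak p)$ for every $M\in\cT$. By \cite[Theorem~1.3]{DS}, the $\cA$-module $M\otimes\cA$ lies in the localizing subcategory generated by those $K(\mathfrak p)$ for which this coproduct is nonzero. Together with Corollary~\ref{cor:atlas}, this gives
\begin{equation}\label{eq:loc}
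\Loc_\otimes(M)=\Loc_\otimes\big(K(\mathfrak p)\mid M\otimes K(\mathfrak p)\neq0\big).
\end{equation}
In particular, the $K(\mathfrak p)$ detect zero objects.

The algebra $K(\mathfrak p)\otimes K(\mathfrak q)$ is a Koszul object on a localization of $\cA\otimes\cA$, whose cohomology is noetherian. By Nakayama's lemma it is nonzero exactly when $B'$ has a prime over $(\mathfrak p,\mathfrak q)$. In other words,
\begin{equation}\label{eq:same}
K(\mathfrak p)\otimes K(\mathfrak q)\neq0\iff\text{$\mathfrak p$ and $\mathfrak q$ have the same image in $|\cY|$.}
\end{equation}
Hence the condition $M\otimes K(\mathfrak p)\neq0$ depends only on the image of~$\mathfrak p$, and defines a subset $\Supp M\subseteq|\cY|$.

\subsection*{Proof of Theorem~\ref{thm:loc}}
By \eqref{eq:loc}, a localizing tensor ideal is generated by the $K(\mathfrak p)$ lying over its support. So it is determined by that support. By \eqref{eq:same}, the $K(\mathfrak p)$ over a given subset generate an ideal whose support is exactly that subset. \qed

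\subsection*{The spectrum}
Sending $\mathfrak p$ to the kernel of $K(\mathfrak p)\otimes-$ defines a map $\sigma\colon|\cY|\to\Spc\cK$.

\begin{prop}\label{prop:spc}
The map $\sigma$ is a homeomorphism.
\end{prop}

\begin{proof}
For $X\in\cK$, the preimage of $\supp X$ in $\Spec A$ is the support of the finitely generated module $H^*(X\otimes\cA)$. So $\sigma$ is continuous. It is spectral because $|\cY|$ is noetherian. Its image is therefore closed in the constructible topology. The image is also dense in that topology, since every nonempty set $\supp X\smallsetminus\supp X'$ has a nonzero idempotent, which some $K(\mathfrak p)$ detects. Thus $\sigma$ is surjective.

Suppose $K(\mathfrak p)$ and $K(\mathfrak q)$ have the same kernel. The vanishing of Schur functors determines superdimension, so each compact object has the same dimension at both points. If $K(\mathfrak p)\otimes K(\mathfrak q)$ were zero, the unit of $K(\mathfrak p)$ would factor through a map $b\colon\unit\to X$ with $X$ compact and $b\otimes K(\mathfrak q)=0$. The total dimension of $\cone b$ would then be $\dim X-1$ at $\mathfrak p$ and $\dim X+1$ at $\mathfrak q$, a contradiction. By \eqref{eq:same}, $\sigma$ is injective. In particular it identifies the two constructible topologies.

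It remains to show that a closed subset $V$ of $|\cY|$ is closed in $\Spc\cK$. We adapt an argument of Lau \cite{Lau}. The local cohomology objects of the algebras $\cO^n$ along $V$ are compatible with base change. By Lemma~\ref{lem:descent} they define a map $e\to\unit$ in $\cT$ which is invertible at the points of $V$, with $e$ vanishing at all other points.

Let $\overline V$ be the closure of $V$ in $\Spc\cK$, and suppose $\overline V\neq V$. The set $\overline V\smallsetminus V$ is closed in the constructible topology, so it contains a point $y$ with no proper generization in it. We pass to the local category $\cK_y$, and intersect all subsets with its spectrum. There $\overline V=V\cup\{y\}$, and $V$ is nonempty and constructible.

By compactness of the constructible topology, there is a nonzero $Z_1\in\cK_y$ whose support is disjoint from~$V$. For the same reason there is $Z\in\cK_y$ with
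\[
\overline V\subseteq\supp Z\subseteq V\sqcup\supp Z_1.
\]
Let $e_1$ be the idempotent supported on $\supp Z_1$. The map $(e\oplus e_1)\otimes Z\to Z$ is invertible at every $K(\mathfrak p)$, hence invertible. So $e\otimes Z$ is a nonzero object of $\cK_y$ whose support misses the unique closed point~$y$. This is impossible.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}
Lemma~\ref{lem:descent} gives $\cT\simeq D(\cY,\cO)$. The objects of $\cK$ are exactly the dualizable objects of $\cT$, so $\cK\simeq\Perf(\cY,\cO)$. In view of Proposition~\ref{prop:spc}, it only remains to prove that the separated finite type morphism $\cX\to\Spec R^\ev$ is universally closed.

For this it suffices that $\cX\times\mathbb A^n\to\Spec R^\ev[t]$ be closed for all $t=(t_1,\dots,t_n)$. This is \cite[Tag 05JX]{Stacks}, applied to a finite cover of $\cX$ by a scheme \cite[Th\'eor\`eme~16.6]{LMB}.

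The algebra $\cA[t]$ in $\cS_{k[t]}$ has all the properties of $\cA$ in $\cT$ used in this section, and its stack is $\cX\times\mathbb A^n$. So the proof of Proposition~\ref{prop:spc} identifies $\Spc\cS^c_{k[t]}$ with the noetherian space $|\cX\times\mathbb A^n|$. Every closed subset is therefore the support of a compact object~$W$. A prime $\mathfrak q$ of $R^\ev[t]$ lies in the image of this support if and only if the Koszul object of $W_{\mathfrak q}$ on generators of $\mathfrak q$ is nonzero. By (b) and Nakayama's lemma, this means that $W_{\mathfrak q}\neq0$. The image is thus the support of the finitely generated module $\End(W)$, which is closed. \qed

\subsection*{Proof of Corollary~\ref{cor:tel}}
The idempotent \cite{BF} of a point $y\in\Spc\cK$ is nonzero at $K(\mathfrak p)$ exactly when $\mathfrak p$ lies over~$y$. Since the $K(\mathfrak p)$ detect zero objects, $\Supp$ is the Balmer--Favi support. Theorem~\ref{thm:loc} then says that $\cT$ is stratified in the sense of \cite{BHS}. A stratified category with noetherian spectrum satisfies the telescope conjecture, by \cite[Theorem~9.11]{BHS}. \qed

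\subsection*{The case of classical stacks}
We finish with the proof of Theorem~\ref{thm:classical}. If $\cX$ is a smooth proper Deligne--Mumford stack, then $\Perf(\cX)$ is smooth and proper \cite{BLS}, and its primes are the kernels of pullback to field-valued points \cite{Hall}.

Conversely, assume the stated conditions. Then $R$ is finite dimensional, so the stack $\cX$ of Theorem~\ref{thm:main} is proper over~$k$. Let $y\in|\cY|$ be the kernel of $\cK\to\Perf(E)$, with $E$ algebraically closed. This functor corresponds to an affine algebra $Q$ in $\cT$ with $H^*Q=E$, and $Q[u^{\pm1}]$ is a geometric point of~$\cS$. Since $\cA\otimes_\cS Q[u^{\pm1}]$ is a nonempty product of copies of $Q[u^{\pm1}]$, there is an algebra map $\cA\to Q[u^{\pm1}]$. It induces a cosimplicial map
\[
\cA^{\otimes_\cT\bullet+1}\longrightarrow Q\otimes_k k[u^{\pm1}]^{\otimes\bullet+1},
\]
hence a morphism $B\mathbb G_{m,E}\to\cY$ over $B\Gm$ with image~$y$.

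Thus the character $\omega$ of the stabilizer of $y$ has a section. Its kernel is finite, so it maps the identity component of the stabilizer isomorphically onto~$\Gm$. As $\cY$ is reduced and the stabilizers are smooth of constant dimension, their identity components form a smooth open subgroup of the inertia \cite[Exp.~VI$_{\mathrm B}$, 4.4]{SGA3}. The character $\omega$ identifies this subgroup with~$\Gm$. Rigidifying along it \cite[Appendix~A]{AOV} exhibits $\cY$ as a $\Gm$-gerbe, which is trivialized by the weight one line bundle~$\omega$. Hence $\cY\cong\cX\times B\Gm$ over~$B\Gm$.

Choose an \'etale surjection $U\to\cX$ with $U$ affine, and let $U_\bullet$ be its \v Cech nerve. The affine \'etale morphism $U\times B\Gm\to\cY$ lifts uniquely to compatible \'etale algebras over the $\cO^n$ \cite[Theorem~7.5.0.6]{HA}. By descent it defines an algebra $\cA_0$ in $\cT$, and $\cA_0\otimes-$ is conservative.

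Quasi-coherent sheaves on $U\times B\Gm$ are graded $\cO(U)$-modules and have no higher cohomology. So for an $\cA_0$-module $N$ the spectral sequence in Lemma~\ref{lem:descent} collapses, and the groups $H^iN$ are the weight spaces of the two sheaves defined by $H^0(N\otimes\cA)$ and $H^1(N\otimes\cA)$. In particular $H^*N=0$ implies $N=0$, so $\cA_0$ is affine. Likewise $\Gamma\cA_0^{\otimes\bullet+1}$ is the ordinary cosimplicial ring $\cO(U_\bullet)$. Applying Lemma~\ref{lem:descent} to $\cA_0$, we obtain
\[
\cT\simeq\lim D(\cO(U_\bullet))=D_{\mathrm{qc}}(\cX),
\]
and passing to dualizable objects gives $\cK\simeq\Perf(\cX)$. \qed

\end{document}
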